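# Milnor's conjecture for the compact classical groups in the stable range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Milnor conjectured that a Lie group and its underlying discrete group have the same homology with finite coefficients. We prove this for $O(n)$, $U(n)$ and $Sp(n)$ in all degrees below $n$, and hence for $O(\infty)$, $U(\infty)$ and $Sp(\infty)$ in all degrees. We identify the homotopy groups of the corresponding plus constructions with fixed subgroups in algebraic K-theory. We also prove the conjecture in degree two for every Lie group.

## 1. Introduction

For a Lie group $G$, let $G^\delta$ be $G$ with the discrete topology. Milnor's isomorphism conjecture [Mil], also called the Friedlander–Milnor conjecture, asserts that
$$\eta_*\colon H_i(BG^\delta;\mathbb F_\ell)\longrightarrow H_i(BG;\mathbb F_\ell)$$
is an isomorphism for every $i$ and every prime $\ell$.

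### Previous results

- Milnor proved the conjecture for solvable groups. He also proved that $\eta_*$ is onto when $G$ has finitely many components.
- Suslin [Sus] proved it in a stable range for general linear groups. Galatius, Kupers and Randal-Williams [GKR] enlarged the range for $GL_n(\mathbb C)$. Karoubi [Kar] proved the stable statement for groups of hyperbolic forms, such as $O(n,n)$ and $U(n,n)$; see also [BKØ, §8]. These results do not cover compact groups.
- Sah [Sah] proved homological stability for the compact classical groups made discrete, but the stable homology was identified only in low degrees. The strongest result I know is that of Bökstedt, Brun and Dupont [BBD]: $O(n)$ and the isometry group of hyperbolic $n$-space have the same discrete homology below degree $n$. This settles degree three for $SU(2)$; see [Dup].
- Degree two was treated by Sah and Wagoner [SW], Sah [Sah], and Dupont, Parry and Sah [DPS]. To my knowledge, the ten non-quasi-split real forms of $F_4,E_6,E_7,E_8$ remained open.

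As far as I know, no nonabelian compact connected Lie group was known to satisfy the conjecture in any degree above three, and the stable case was open as well. Morel's approach [Mor] concerns groups over separably closed fields. The preprint [Amr] claims the full conjecture, but later work such as [GKR] treats it as open. Neither [Mor] nor [Amr] is used here.

### New results

Let $D$ be $\mathbb R$, $\mathbb C$ or $\mathbb H$, with its standard conjugation. Let $D^{p,q}$ be the hermitian space with $p$ positive and $q$ negative squares. Its isometry group $G_{p,q}$ is $O(p,q)$, $U(p,q)$ or $Sp(p,q)$. Write $G_p=G_{p,0}$ for the compact group. An index $\infty$ denotes the union over all finite values, with the colimit topology.

**Theorem A.** *For every prime $\ell$, the map $H_i(BG_{p,q}^\delta;\mathbb F_\ell)\to H_i(BG_{p,q};\mathbb F_\ell)$ is an isomorphism for $i<\max(p,q)$. In particular, Milnor's conjecture holds for $O(n)$, $U(n)$ and $Sp(n)$ in degrees $i<n$, and for $O(\infty)$, $U(\infty)$ and $Sp(\infty)$ in all degrees.*

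Let $\theta$ be the involution of the algebraic K-group $K_i(D)$ induced by $g\mapsto(g^*)^{-1}$.

**Theorem B.** *For every $i\ge1$, the inclusion $G_\infty\subset GL(D)$ induces an isomorphism*
$$\pi_i\big((BG_\infty^\delta)^+\big)\;\cong\;K_i(D)^\theta .$$

No prime is inverted here. By the Milnor–Moore theorem, it follows that $H_*(BG^\delta_\infty;\mathbb Q)$ is the free graded-commutative algebra on $\bigoplus_{i\ge1}K_i(D)^\theta\otimes\mathbb Q$.

**Theorem C.** *(a) Milnor's conjecture holds in degrees $i\le2$ for every Lie group.*

*(b) It holds in degree $3$ for every compact Lie group with no simple factor of type $A_2$, $C_3$, $F_4$ or $G_2$. This includes the compact groups $E_6$, $E_7$ and $E_8$.*

The conjecture outside these ranges is not settled here.

### Method

The starting point is Gramlich's geometric proof [Gra] of Borovoi's theorem [Bor] that a simply connected compact semisimple Lie group is the amalgam of its fundamental rank two subgroups. The compact group acts on a geometry belonging to a larger noncompact group. That geometry is simply connected, so Tits' lemma recovers the abstract group from its stabilizers. We use this principle in homological form for three kinds of geometry.

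1. For negative frames in $D^{\infty,q}$, every stabilizer is a copy of $G_\infty$ (Section 3).
2. Positive subspaces of $D^{p,q}$ give the range in Theorem A (Section 5).
3. Buildings and point–line geometries give Theorem C (Section 6).

The main new step is Proposition 3.4: the orbit complex of the first geometry is acyclic. Coning in orbit complexes goes back to [Sah], and the idea of subdividing first comes from [BBD].

## 2. Preliminaries

Fix a prime $\ell$. Homology has coefficients in $\mathbb F_\ell$, except in Section 3, where it is integral. For a map $E\to B$, we write $H_*(B,E)$ for the reduced homology of the mapping cone. For a group $\Lambda$ acting on $Z$, we write $Z_{h\Lambda}=E\Lambda\times_\Lambda Z$.

The relative Serre spectral sequence gives the following.

**Lemma 2.1.** *Let $F\to E\to B$ be a fibre sequence with $B$ connected. If $\tilde H_i(F)=0$ for $i<m$, then $H_i(B,E)=0$ for $i\le m$, and $H_{m+1}(B,E)$ is the group of coinvariants $\tilde H_m(F)_{\pi_1B}$.*

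### Results of Milnor and Sah

The homotopy fibre of $BG^\delta\to BG$ is $F(G)=G_{hG^\delta}$. We use three facts about Lie groups from [Mil].

- **(M1)** $F(G)$ is connected, and its homotopy type depends only on the Lie algebra. Products of groups give products, and extensions give fibre sequences.
- **(M2)** If the Lie algebra is solvable, then $\tilde H_*(F(G))=0$.
- **(M3)** If $\pi_0G$ is finite, then $\eta_*$ is onto.

Call $G$, or its Lie algebra, **$m$-good** if $\tilde H_i(F(G))=0$ for $i\le m$. By Lemma 2.1, this implies that $\eta_*$ is an isomorphism in degrees $\le m$. By (M1) and (M2), a Lie algebra is $m$-good if the simple factors of its semisimple quotient are.

Put $R_i(G)=H_{i+1}(BG,BG^\delta)$. If $\pi_0G$ is finite, this is the kernel of $\eta_*$ in degree $i$, by (M3). If $G$ is $(m-1)$-good, then Lemma 2.1 gives
$$R_m(G)=H_m(F(G))_{\pi_0G}.\tag{1}$$
Hence a connected group $G$ is $m$-good exactly when $R_i(G)=0$ for all $i\le m$.

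We also use Sah's stability theorem ([Sah, §1]; see [Ess] for an exposition).

- **(S)** $H_i(BG_{n+1}^\delta,BG_n^\delta;\mathbb Z)=0$ for $i\le n$.

### Hermitian K-theory

Let $K(D)$ be the connective K-theory spectrum and $GW(D)$ the Grothendieck–Witt spectrum of [Sch]. Their topological versions are obtained by applying these functors to the simplicial ring of continuous maps $\Delta^\bullet\to D$ and realizing. By [Sch, §10 and Appendix A], the base components of the infinite loop spaces of $K$, $K_{\rm top}$, $GW$ and $GW_{\rm top}$ are
$$(BGL(D)^\delta)^+,\qquad BGL(D),\qquad (BG_{\infty,\infty}^\delta)^+,\qquad BG_{\infty,\infty}.$$
Let $\Phi$ be the fibre of $K(D)\to K_{\rm top}(D)$, and let $\Psi$ be the fibre of $GW(D)\to GW_{\rm top}(D)$.

The next statement is a form of the theorems of Suslin and Karoubi. We derive it from published results in the exact form needed.

**Proposition 2.2.** *The groups $\pi_i\Phi$ and $\pi_i\Psi$ are rational vector spaces and vanish for $i\le0$. The forgetful map identifies $\pi_i\Psi$ with $(\pi_i\Phi)^\theta$.*

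*Proof.* Suslin's theorem says that $K(D)\to K_{\rm top}(D)$ is an equivalence with any finite coefficients ([Sus]; see [Wei, §VI.3] for all three $D$). So the groups $\pi_i\Phi$ are uniquely divisible. The comparison map is bijective on $\pi_0$ and onto on $\pi_1$, so $\pi_i\Phi=0$ for $i\le0$.

By [Sch, Theorem 7.6], there is a natural fibre sequence
$$K_{hC_2}\to GW\to L.$$
Here $C_2$ acts by duality, the first map is induced by the hyperbolic functor, and $L$ is naturally $4$-periodic. Realization gives the same sequence for the topological versions.

The map $GW(D)\to GW_{\rm top}(D)$ is an isomorphism on negative homotopy groups, which on both sides are the Witt groups of $D$ [Sch, Remark 10.4]. Since $K$ and $K_{\rm top}$ are connective, $L\to L_{\rm top}$ is an isomorphism in negative degrees. By periodicity it is an equivalence.

Therefore $\Psi\simeq\Phi_{hC_2}$, and $\pi_i\Psi=(\pi_i\Phi)_{C_2}$. The hyperbolic map followed by the forgetful map is $1+\theta$. On a rational vector space, this identifies coinvariants with invariants. ∎

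## 3. The geometry of negative frames

Let $Y_q$ be the homotopy pullback of
$$BG_{\infty,q}^\delta\longrightarrow BG_{\infty,q}\longleftarrow BG_\infty .$$

**Theorem 3.1.** *For $0\le q\le\infty$, the natural map $BG_\infty^\delta\to Y_q$ is an isomorphism on integral homology.*

For $D=\mathbb R$ and $q=1$, this is the stable form of the theorem of [BBD].

The case $q=0$ is trivial, and $q=\infty$ follows from the finite cases by passing to the colimit. So fix $1\le q<\infty$, and put $V=D^{\infty,q}$ and $G=G_{\infty,q}$.

For linear maps $f,g\colon D^q\to V$, let $f^*g$ be the $q\times q$ matrix of inner products of their columns. Inequalities between hermitian matrices refer to the positive semidefinite order, and $<0$ means negative definite. A real number stands for that multiple of the identity matrix. Put
$$X=\{f: f^*f=-1\},\qquad N=\{f:f^*f<0\}.$$

By Witt's theorem, $X=G/G_\infty$, so $Y_q\simeq X_{hG^\delta}$. The map in Theorem 3.1 is induced by the inclusion of the standard frame, whose stabilizer is $G_\infty$. The homotopy $f\mapsto f(-f^*f)^{-s/2}$, $0\le s\le1$, retracts $N$ equivariantly onto $X$. Thus
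$$Y_q\simeq N_{hG^\delta}.$$

Let $S_k$ be the set of tuples $(f_0,\dots,f_k)$ whose real convex hull lies in $N$. Repetitions and linear dependences are allowed. Let $C_k=\mathbb Z[S_k]$, with the usual alternating boundary. This is the complex of affine singular chains of $N$.

**Lemma 3.2.** *The inclusion of $C_*$ into the singular chain complex of $N$ is a quasi-isomorphism.*

*Proof.* By passing to colimits, it suffices to treat an open subset of a finite-dimensional real vector space. Barycentric subdivision and its standard chain homotopy preserve affine chains. So the usual proof gives Mayer–Vietoris sequences for affine chains. The two homologies agree on convex open sets, hence by induction on finite unions of such sets, hence on every open set. ∎

### Orbits and stabilizers

The Gram matrix of $\sigma=(f_0,\dots,f_k)$ is the block matrix $A=(A_{ij})=(f_i^*f_j)$. Let $\Gamma_k$ be the set of Gram matrices of elements of $S_k$. The $i$-th face map deletes the $i$-th block row and column. Let $W_\sigma\subset V$ be the sum of the images of the $f_i$.

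For a positive definite space $E$, let $\operatorname{Iso}(E)$ be the group of isometries that are the identity on the orthogonal complement of some finite-dimensional subspace. We give it the discrete topology.

**Lemma 3.3.** *The Gram matrix gives a bijection $S_k/G\to\Gamma_k$. The space $W_\sigma^\perp$ is positive definite of countably infinite dimension, and the stabilizer of $\sigma$ is $\operatorname{Iso}(W_\sigma^\perp)$.*

*Proof.* The space $W_\sigma$ contains $f_0(D^q)$. This is a maximal negative definite subspace of $V$, so its orthogonal complement is positive definite. Hence $W_\sigma$ is nondegenerate and $W_\sigma^\perp$ is positive definite. The description of the stabilizer follows.

Nondegeneracy also identifies $W_\sigma$ with $D^{(k+1)q}/\ker A$. So two tuples with the same Gram matrix differ by an isometry of their spans. Witt's theorem, applied in some $D^{p,q}$, extends this isometry to an element of $G$. ∎

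**Proposition 3.4.** *The complex $\mathbb Z[\Gamma_*]$ has the homology of a point.*

*Proof.* Let $z$ be a $k$-cycle, of augmentation zero if $k=0$. We show that $z$ is a boundary. Let $J$ denote the all-ones matrix indexed by the vertices of a simplex, so that $J\otimes a$ has every block equal to $a$.

*Step 1: subdivision.* Lift $z$ to a chain $c\in C_k$, which need not be a cycle. The union of the convex hulls of its simplices is a compact subset of $N$. Choose $\lambda,M>0$ such that
$$-M\le f^*f\le-2\lambda$$
on this set.

Barycentric subdivision and its chain homotopy to the identity commute with $G$. By Lemma 3.3 they descend to $\mathbb Z[\Gamma_*]$. So we may subdivide $c$ repeatedly without changing the class of $z$ or the constants $\lambda$ and $M$. By uniform continuity of $(f,g)\mapsto f^*g$, we may then assume that every matrix $A$ in $z$ satisfies
$$\|A-J\otimes A_{00}\|\le\lambda$$
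in operator norm. Consequently
$$A+\lambda+J\otimes M=(A-J\otimes A_{00}+\lambda)+J\otimes(A_{00}+M)\ge0 .$$

Thus every matrix in $z$ satisfies the following two conditions:
$$\sum_{i,j}t_it_jA_{ij}\le-2\lambda\quad\text{whenever } t_i\ge0 \text{ and } \sum_i t_i=1,\tag{2}$$
$$A+\lambda+J\otimes M\ge0.\tag{3}$$
Both conditions pass to faces. They define a subcomplex $\Gamma'_*\subset\Gamma_*$ that contains $z$.

*Step 2: a prism.* Let $A\in\Gamma'_r$ be the Gram matrix of $\sigma=(f_0,\dots,f_r)$. Choose maps $w_i\colon D^q\to W_\sigma^\perp$ with $w_i^*w_j=\lambda\delta_{ij}$, and put $f_i'=f_i+w_i$.

A convex combination of the $f_i$ and the $f'_i$ has the form $g=f+\sum s_iw_i$, where $f$ lies in the convex hull of $\sigma$, $s_i\ge0$ and $\sum s_i\le1$. By (2),
$$g^*g=f^*f+\lambda\sum s_i^2\le-\lambda .$$
So the prism
$$\sum_{i=0}^r(-1)^i(f_0,\dots,f_i,f'_i,\dots,f'_r)$$
lies in $C_{r+1}$. Its image $P(A)\in\mathbb Z[\Gamma_{r+1}]$ depends only on $A$, and the construction is compatible with faces.

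The Gram matrix of $(f_0',\dots,f_r')$ is $T(A)=A+\lambda$. The prism identity gives
$$\partial P(A)+P(\partial A)=T(A)-A.$$
Hence $z$ is homologous to $T(z)$.

*Step 3: a cone.* Fix $e\colon D^q\to V$ with $e^*e=-M$. Let $A\in\Gamma'_r$. The space $e(D^q)^\perp$ is positive definite and infinite-dimensional. So by (3) there are maps $u_0,\dots,u_r\colon D^q\to e(D^q)^\perp$ with
$$(u_i^*u_j)=A+\lambda+J\otimes M .$$
The tuple $(e+u_0,\dots,e+u_r)$ then has Gram matrix $T(A)$. By Step 2, $T(A)\in\Gamma_r$. Therefore $-M+u^*u<0$ for every convex combination $u$ of the $u_i$.

A point in the convex hull of $(e,e+u_0,\dots,e+u_r)$ has the form $e+su$ with $0\le s\le1$, and
$$(e+su)^*(e+su)=-M+s^2u^*u\le-M+u^*u<0 .$$
So this tuple lies in $S_{r+1}$. Its Gram matrix $Q(A)$ is $T(A)$ bordered by blocks equal to $-M$, and so depends only on $A$.

For $r>0$ we have $\partial Q(A)=T(A)-Q(\partial A)$. For $r=0$ we have $\partial Q(A)=T(A)-v$, where $v\in\Gamma_0$ is the matrix $-M$. In both cases $T(z)=\partial Q(z)$. ∎

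### Proof of Theorem 3.1

Let $E$ and $E'$ be positive definite spaces of countably infinite dimension. An isometric embedding $E\to E'$ induces a homomorphism $\operatorname{Iso}(E)\to\operatorname{Iso}(E')$.

The induced map on group homology does not depend on the embedding. Indeed, every homology class comes from the isometry group of a finite-dimensional subspace $E_0\subset E$. Any two embeddings of $E_0$ differ by an element of $\operatorname{Iso}(E')$, and inner automorphisms act trivially on homology.

By Gram–Schmidt, all such spaces are isometric to $D^\infty$. So the groups $H_j(\operatorname{Iso}(E))$ are canonically identified with $H_j(G_\infty^\delta)$, and every embedding induces the identity.

By Lemmas 3.2 and 3.3 and Shapiro's lemma, there is a spectral sequence
$$E^1_{k,j}=H_j(G^\delta;C_k)=\bigoplus_{[\sigma]\in\Gamma_k}H_j(\operatorname{Iso}(W_\sigma^\perp))\ \Longrightarrow\ H_{k+j}(Y_q).$$
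Each face map is an inclusion of stabilizers followed by a conjugation, so it is induced by an isometric embedding. Hence the coefficients are constant:
$$E^2_{k,j}=H_k\big(\Gamma_*;H_j(G_\infty^\delta)\big).$$
By Proposition 3.4, this vanishes for $k>0$ and equals $H_j(G_\infty^\delta)$ for $k=0$. The edge map is induced by the inclusion of the standard frame, so that inclusion induces an isomorphism. ∎

## 4. The stable theorems

**Proposition 4.1.** *For $0\le q\le\infty$, the map $BG^\delta_{\infty,q}\to BG_{\infty,q}$ is an isomorphism on $\mathbb F_\ell$-homology.*

*Proof.* By the definition of $Y_q$, there is a fibre sequence
$$F(G_{\infty,q})\to Y_q\to BG_\infty .\tag{4}$$

The map from $BG^\delta_{\infty,\infty}$ to its plus construction is acyclic, and acyclic maps are preserved by homotopy pullback. So $F(G_{\infty,\infty})$ has the homology of $\Omega^\infty\Psi$. By Proposition 2.2, this is a connected infinite loop space with rational homotopy groups. It is therefore $\mathbb F_\ell$-acyclic.

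By (4), $Y_\infty\to BG_\infty$ is an $\mathbb F_\ell$-homology isomorphism. By Theorem 3.1, so is $BG_\infty^\delta\to BG_\infty$. This proves the cases $q=\infty$ and $q=0$.

Now let $q$ be finite. By Theorem 3.1 again, $Y_q\to BG_\infty$ is an $\mathbb F_\ell$-homology isomorphism. By Lemma 2.1, $F(G_{\infty,q})$ is then $\mathbb F_\ell$-acyclic, provided that $\pi_0G_\infty$ acts trivially on its homology. It remains to check this.

Write $G=G_{\infty,q}$. The space $F(G)$ is the classifying space of the topological groupoid with objects $x\in G$ and arrows $x\to\gamma x$ for $\gamma\in G^\delta$. The group $\pi_0G_\infty$ acts by right translation. Every homology class comes from some $F(G_{p,q})$. Every component of $G_\infty$ contains an element $g$ commuting with $G_{p,q}$: take the identity or a reflection in a new coordinate. The arrows $x\to gx=xg$ form a natural transformation from the inclusion $F(G_{p,q})\to F(G)$ to its right translate. So the action is trivial. ∎

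### Proof of Theorem B

Consider the square
$$\begin{array}{ccc}(BG_\infty^\delta)^+&\longrightarrow&(BG_{\infty,\infty}^\delta)^+\\ \downarrow&&\downarrow\\ BG_\infty&\longrightarrow&BG_{\infty,\infty}.\end{array}$$
Its corners are the base components of the group completions of four groupoids under orthogonal sum: positive definite or nondegenerate hermitian spaces, with discrete or topological isometry groups. So it is a square of infinite loop maps.

Let $Z$ be its homotopy pullback. The map $Y_\infty\to Z$ is a pullback of an acyclic map. By Theorem 3.1, $(BG_\infty^\delta)^+\to Z$ is therefore an integral homology isomorphism. Both spaces are connected H-spaces, so it is a weak equivalence.

Thus the left vertical map has fibre $\Omega^\infty\Psi$. Forgetting the form and using Proposition 2.2, we obtain a map of exact sequences:
$$\begin{array}{ccccccccc}
\pi_{i+1}BG_\infty&\to&(\pi_i\Phi)^\theta&\to&\pi_i(BG_\infty^\delta)^+&\to&\pi_iBG_\infty&\to&(\pi_{i-1}\Phi)^\theta\\
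\downarrow&&\downarrow&&\downarrow&&\downarrow&&\downarrow\\
\pi_{i+1}BGL(D)&\to&\pi_i\Phi&\to&K_i(D)&\to&\pi_iBGL(D)&\to&\pi_{i-1}\Phi .
\end{array}$$
The first and fourth vertical maps are isomorphisms, by polar decomposition. The second and fifth are the inclusions. By the four lemma, the middle map is injective.

The involution $\theta$ acts on the lower row. It fixes the image of the upper row, because it is the identity on $G_\infty$.

Let $x\in K_i(D)^\theta$. Since the fifth vertical map is injective, the image of $x$ in $\pi_iBGL(D)$ lifts to $\pi_i(BG^\delta_\infty)^+$. After subtracting this lift, we may assume that $x$ is the image of some $y\in\pi_i\Phi$.

Then $y-\theta y$ maps to zero in $K_i(D)$. So it comes from $\pi_{i+1}BGL(D)$ and is fixed by $\theta$. It is also negated by $\theta$, and it lies in a rational vector space, so it is zero. Hence $y\in(\pi_i\Phi)^\theta$, and $x$ lies in the image of the middle map. ∎

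## 5. Positive subspaces and the proof of Theorem A

For compact groups, Theorem A already follows from Proposition 4.1 and (S). For indefinite groups we extend (S) with the same range.

For a finite-dimensional hermitian space $V$, possibly degenerate, let $\operatorname{Pos}(V)$ be the poset of nonzero positive definite subspaces. The positive index of $V$ is the largest dimension of a positive definite subspace.

**Lemma 5.1.** *If $V$ has positive index $p$, then $\tilde H_i(\operatorname{Pos}(V))=0$ for $i<p-1$.*

*Proof.* We use induction on $p$. The empty poset has reduced homology only in degree $-1$, which settles $p=0$.

For $p\ge1$, choose a positive line $L$, and let $\pi\colon V\to L^\perp$ be the orthogonal projection. The subposet
$$P_0=\{W: W+L\text{ is positive definite}\}$$
is contractible, by $W\le W+L\ge L$. Add the remaining subspaces in order of decreasing dimension. When a subspace $W$ of dimension $m$ is added, its link is the join of two posets.

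The upper one consists of all positive subspaces strictly containing $W$. It is isomorphic to $\operatorname{Pos}(W^\perp)$, and $W^\perp$ has positive index $p-m$.

The lower one consists of the subspaces $W'\subset W$ that lie in $P_0$. Since $W\notin P_0$, we have $L\not\subset W$, so $\pi$ is injective on $W$. Also $W'+L=L\oplus\pi W'$. So the lower poset is isomorphic to $\operatorname{Pos}(\pi W)$. The space $\pi W$ is not positive definite, but it contains the positive subspace $W\cap L^\perp$. Its positive index is therefore $m-1$.

By induction, the join has reduced homology only in degrees at least
$$(p-m-1)+(m-2)+1=p-2.$$
Coning it off contributes relative homology only in degrees at least $p-1$. ∎

**Proposition 5.2.** *$H_i(BG^\delta_{p+1,q},BG^\delta_{p,q})=0$ for $i\le p$.*

*Proof.* Let $\mathcal P_p$ be the poset of subspaces $Z\subset D^{p,q}$ that contain a negative definite subspace of dimension $q$. It has a largest element, so its $G^\delta_{p,q}$-equivariant homology is $H_*(BG^\delta_{p,q})$.

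Each $Z$ is isometric to $D^{k,q}$ for some $0\le k\le p$. For fixed $k$ these subspaces form one orbit, with stabilizer $G_{k,q}\times G_{p-k}$. Filter $\mathcal P_p$ by $k$.

Taking orthogonal complements in $Z$ identifies the poset strictly below $Z$ with the opposite of $\operatorname{Pos}(Z)$. Let $C^{(k)}$ be the augmented chain complex of $\operatorname{Pos}(D^{k,q})$ over $\mathbb F_\ell$, shifted up by one. The chain complex of the $k$-th filtration quotient is induced from $C^{(k)}$, on which the factor $G_{p-k}$ acts trivially. By Shapiro's lemma and the Künneth formula, its equivariant homology is
$$M^{(k)}\otimes H_*(BG^\delta_{p-k}),\qquad\text{where } M^{(k)}=H_*(G^\delta_{k,q};C^{(k)}).$$
By Lemma 5.1, $M^{(k)}$ vanishes below degree $k$.

The inclusion $\mathcal P_p\subset\mathcal P_{p+1}$ preserves the filtrations. For $k\le p$, the relative homology of the $k$-th quotients is
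$$M^{(k)}\otimes H_*(BG^\delta_{p+1-k},BG^\delta_{p-k}).$$
By (S), this vanishes below degree $k+(p+1-k)=p+1$. For $k=p+1$ the relative term is $M^{(p+1)}$, which also vanishes below degree $p+1$. ∎

**Proof of Theorem A.** Since $G_{p,q}\cong G_{q,p}$, we may assume $p\ge q$. By Proposition 5.2, $BG^\delta_{p,q}\to BG^\delta_{\infty,q}$ is a homology isomorphism in degrees $i<p$. The same holds for $BG_{p,q}\to BG_{\infty,q}$, because $G_{p,q}\simeq G_p\times G_q$ and $G_{p+1}/G_p$ is a sphere of dimension at least $p$. Now apply Proposition 4.1. ∎

**Corollary 5.3.** *The Lie algebras $\mathfrak{su}(n)$ and $\mathfrak{sp}(n)$ are $(n-1)$-good. So is $\mathfrak{so}(n)$ for odd $n$.*

*Proof.* By Theorem A and (M3), $R_i(G_n)=0$ for $i<n$. The groups $U(n)$ and $Sp(n)$ are connected, so they are $(n-1)$-good. By (M1) and (M2), $F(U(n))$ and $F(SU(n))$ have the same homology. For odd $n$, the connected group $SO(n)$ is a retract of $O(n)$. ∎

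## 6. Amalgams and the proof of Theorem C

### A homological form of Tits' lemma

Let $G$ be a connected Lie group and $I$ a finite set. Let $(G_J)_{J\subsetneq I}$ be closed subgroups with $G_J\subset G_{J'}$ for $J\subset J'$. Put
$$\Delta=\operatorname{hocolim}_J\,(G/G_J)^\delta,\qquad \Delta^{\rm top}=\operatorname{hocolim}_J\,G/G_J .$$
If the $G_J$ are the stabilizers of the faces of a chamber in a flag-transitive geometry, then $\Delta$ is the flag complex of that geometry.

**Lemma 6.1.** *Let $m\ge1$, and suppose that*

1. *$\tilde H_i(\Delta)=0$ for $i<m-1$, and $\tilde H_{m-1}(\Delta)_G=0$;*
2. *$\tilde H_i(\Delta^{\rm top})=0$ for $i\le m$;*
3. *every $G_J$ is $(m-1)$-good.*

*Then $G$ is $(m-1)$-good, and $R_m(G)$ is spanned by the images of the $R_m(G_J)$. In particular, if every $G_J$ is $m$-good, then so is $G$.*

*Proof.* Put
$$E'=\Delta_{hG^\delta}\simeq\operatorname{hocolim}BG_J^\delta,\qquad E=(\Delta^{\rm top})_{hG}\simeq\operatorname{hocolim}BG_J.$$
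By Lemma 2.1, $H_i(BG^\delta,E')=0$ for $i\le m$, and $H_i(BG,E)=0$ for $i\le m+1$. So the total cofibre of the square formed by $E'$, $E$, $BG^\delta$ and $BG$ has no reduced homology in degrees $\le m+1$. Hence
$$H_i(E,E')\to H_i(BG,BG^\delta)$$
is onto for $i\le m+1$.

By hypothesis 3, $H_i(BG_J,BG_J^\delta)=0$ for $i\le m$. The spectral sequence of a homotopy colimit now shows that $H_i(E,E')=0$ for $i\le m$, and that $H_{m+1}(E,E')$ is a quotient of $\bigoplus_JR_m(G_J)$. ∎

We use two standard families of examples.

- If $G$ is compact simple of rank $r$, it acts chamber-transitively on the building of its complexification, as in [Gra, §3]. The stabilizer $G_J$ is connected, and its semisimple part has Dynkin diagram $J$. The space $\Delta^{\rm top}$ is the unit sphere in $\mathfrak g$.
- If $G$ is noncompact, simple and adjoint, of real rank $r$, it acts on its own spherical building, with parabolic stabilizers. The space $\Delta^{\rm top}$ is the unit sphere in $\mathfrak p$, where $\mathfrak g=\mathfrak k\oplus\mathfrak p$ is a Cartan decomposition.

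Both descriptions of $\Delta^{\rm top}$ hold because a closed Weyl chamber is a strict fundamental domain for the maximal compact subgroup, whose orbits are the flag manifolds $G/G_J$. For $r\ge2$ the sphere has dimension at least $4$. In both cases $\tilde H_i(\Delta)=0$ for $i<r-1$, by the Solomon–Tits theorem.

### Triangles

In small rank we use geometries of points and lines in which two distinct points lie on a unique line. The incidence graph $\Delta$ is then connected. Let $(a,b)$ be the path from $a$ to $b$ through their common line, with $(a,a)=0$. Put
$$[a,b,c]=(a,b)+(b,c)+(c,a).$$
These cycles generate $H_1(\Delta)$. They are alternating in $a,b,c$ and vanish on collinear triples. For every point $o$,
$$[a,b,c]=[o,a,b]+[o,b,c]+[o,c,a].\tag{5}$$

The following is Gerling's classical decomposition from the theory of scissors congruence; see [Dup].

**Lemma 6.2.** *Suppose that $a,b,c$ lie in a real hyperbolic or elliptic plane $\Pi$. Suppose that every geodesic of $\Pi$ lies in a line of the geometry, and that every isometry of $\Pi$ is induced by an element of $G$. Then $[a,b,c]=0$ in $H_1(\Delta)_G$.*

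*Proof.* We may assume the triangle is nondegenerate. In the elliptic case, lift it to a spherical triangle. Let $o$ be its incentre, and let the incircle touch $bc$, $ca$, $ab$ at $a'$, $b'$, $c'$. By (5),
$$[a,b,c]=([o,a,c']-[o,a,b'])+([o,b,a']-[o,b,c'])+([o,c,b']-[o,c,a']).$$
The two terms in each bracket are exchanged by the reflection in an angle bisector. ∎

### Proof of Theorem C(a)

We show by induction on dimension that every Lie algebra is $2$-good. We may assume that $G$ is connected, simple and adjoint. Its proper closed subgroups have smaller dimension and so are $2$-good. It therefore suffices to find a geometry satisfying hypotheses 1 and 2 of Lemma 6.1 with $m=2$.

*Compact of rank at least three, or noncompact of real rank at least three.* The building satisfies both hypotheses.

*Noncompact of real rank two.* The building is a thick generalized polygon, and we need $H_1(\Delta)_G=0$. Oriented apartments generate $H_1(\Delta)$, and $G$ permutes them transitively. So they all have the same class $x$ in the coinvariants. By thickness, two opposite vertices are joined by three distinct geodesic paths $\alpha_1,\alpha_2,\alpha_3$. Each difference $\alpha_i-\alpha_j$ with $i\ne j$ is an oriented apartment. The identity
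$$(\alpha_1-\alpha_2)+(\alpha_2-\alpha_3)=\alpha_1-\alpha_3$$
gives $2x=x$, so $x=0$.

*Noncompact of real rank one.* For $SL_2(\mathbb R)$, the conjecture holds in degrees $\le2$ by [SW]. Otherwise $G$ is the identity component of the isometry group of a hyperbolic $n$-space over $\mathbb R$, $\mathbb C$, $\mathbb H$ or the octonions. Here $n\ge2$, and $n\ge3$ in the real case. The group acts flag-transitively on the points and the lines over that algebra.

The space $\Delta^{\rm top}$ is the homotopy pushout of
$$\{\text{points}\}\leftarrow\{\text{flags}\}\to\{\text{lines}\}.$$
The space of points is contractible, and the right-hand map is a bundle with contractible fibres. So $\Delta^{\rm top}$ is contractible.

Given noncollinear points $a,b,c$, let $o$ be the point of the line $ab$ nearest to $c$. By (5),
$$[a,b,c]=[o,b,c]+[o,c,a].$$
In each nondegenerate triangle on the right, one side at $o$ is tangent to the line $ab$ and the other is normal to it.

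The group $G$ is transitive on such pairs of unit tangent vectors. For the associative algebras this is transitivity on orthonormal pairs. For the octonions it is the transitivity of $\operatorname{Spin}(8)$ on $S^7\times S^7$. So each of the two triangles lies in a translate of the standard real hyperbolic plane, all of whose isometries are induced by $G$. Lemma 6.2 gives $H_1(\Delta)_G=0$.

*Compact of rank at most two.* Corollary 5.3 covers $\mathfrak{so}(3)$, $\mathfrak{su}(3)$ and $\mathfrak{so}(5)$. There remains the compact group $G$ of type $G_2$. It acts on the imaginary octonions $\mathbb R^7$, transitively on orthonormal pairs. So it is flag-transitive on the points and lines of $\mathbb RP^6$.

The stabilizer of an orthonormal pair $(u,v)$ is $SU(2)$, which is transitive on the unit sphere of $\{u,v,uv\}^\perp$. Hence the orbit of an orthonormal triple $(u,v,w)$ is determined by the value of the alternating form $\langle uv,w\rangle$. It follows that every rotation of every three-dimensional subspace is induced by $G$. These rotations give all isometries of the corresponding elliptic plane. Lemma 6.2 gives $H_1(\Delta)_G=0$.

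Let $\Sigma_k$ be the space of positive semidefinite real $7\times7$ matrices of trace one and rank at most $k$. The spectral theorem identifies $\Delta^{\rm top}$ with $\Sigma_2$. The space $\Sigma_7$ is convex. For $k\ge3$, the stratum $\Sigma_k\setminus\Sigma_{k-1}$ is a bundle over a Grassmannian whose fibres are open discs of dimension $k(k+1)/2-1\ge5$. So $H_i(\Sigma_7,\Sigma_2)=0$ for $i\le4$, and $\tilde H_i(\Delta^{\rm top})=0$ for $i\le3$. ∎

### Proof of Theorem C(b)

We must show that each compact simple Lie algebra outside the four excluded types is $3$-good.

We first recover the known case $A_1$. Put $M=H_3(F(SU(2)))$. By part (a) and the Künneth formula, $H_3(F(O(4)))=M\oplus M$. The nontrivial component of $O(4)$ exchanges the two summands. By (1), $M\cong R_3(O(4))$, which vanishes by Theorem A.

Corollary 5.3 covers $A_r$ for $r\ge3$, $B_r$ for $r\ge2$, and $C_r$ for $r\ge4$.

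There remain $D_r$ for $r\ge4$ and $E_6,E_7,E_8$. We use induction on the rank. Apply Lemma 6.1 to the building with $m=3$; hypothesis 3 holds by part (a). By (1) and the Künneth formula, $R_3(G)$ is spanned by the images of the groups $R_3(S)$, where $S$ runs over the simple subgroups attached to proper connected subdiagrams.

By the cases already treated and the induction hypothesis, $R_3(S)=0$ unless $S$ has type $A_2$. Every $A_2$ subdiagram of the diagram of $G$ lies in an $A_3$ subdiagram. So in that case $R_3(S)\to R_3(G)$ factors through $R_3$ of a connected group of type $A_3$, which is zero. Hence $R_3(G)=0$. ∎
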